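\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\title{Removability of fractional Brownian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the removability of the graph of fractional Brownian motion for every Hurst index $H$. Almost surely, the graph is conformally removable if and only if $H\ge2/3$, and it is $W^{1,p}$-removable if and only if $H\ge p/(2p-1)$. For $H<2/3$ we construct exceptional homeomorphisms and identify $1-H$ as the threshold for their H\"older exponent. We also find the sharp logarithmic correction for deterministic graphs: all graphs with modulus of continuity $t^{2/3}\log^\eta(1/t)$ are $W^{1,2}$-removable if and only if $\eta\le1/3$.
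\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A compact set $E\subset\C$ is \emph{conformally removable} if the maps $z\mapsto az+b$ are the only homeomorphisms of $\C$ that are conformal off $E$. For $1\le p\le\infty$, it is \emph{$W^{1,p}$-removable} if each continuous function on $\C$ that lies in $W^{1,p}(\C\setminus E)$ also lies in $W^{1,p}(\C)$. The second property becomes weaker as $p$ grows, and for $p=2$ it implies the first~\cite{JS}. See~\cite{You} for a survey.

We study graphs $\Gamma_f=\{(x,f(x)):0\le x\le1\}$ of continuous functions. Kaufman~\cite{K84,K86} found conformally non-removable graphs, including $\alpha$-H\"older ones for $\alpha<1/2$. Tecu~\cite{Tecu} proved that $\alpha$-H\"older graphs are $W^{1,p}$-removable for $\alpha>p/(2p-1)$, and gave non-removable examples for $\alpha<p/(2p-1)$. Doherty and Miller~\cite{DM} showed that the Brownian graph is $W^{1,p}$-removable only for $p=\infty$. Liu~\cite{Liu} then proved that it is not conformally removable, and constructed conformally non-removable $\alpha$-H\"older graphs for all $\alpha<2/3$. Liu also reports that a separate note, which we have not seen, proves removability of H\"older graphs at the endpoint $\alpha=p/(2p-1)$.

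Very recently, Ntalampekos~\cite[Theorem 1.5]{Nta} deduced from a result announced by OpenAI~\cite[Theorem 5.1]{OAI} that a compact planar set is conformally removable if and only if it is $W^{1,2}$-removable. This equivalence recovers Liu's two non-removability statements from~\cite{DM,Tecu}, but it leaves open which graphs are removable. None of our proofs uses it.

Our first result answers this question for fractional Brownian motion, the continuous centered Gaussian process $X$ with $X_0=0$ and $\E(X_t-X_s)^2=|t-s|^{2H}$. We read $p/(2p-1)$ as $1/2$ when $p=\infty$.

\begin{theorem}\label{thm:main}
Let $X$ be a fractional Brownian motion of index $H\in(0,1)$. Almost surely:
\begin{enumerate}
\item[(a)] $\Gamma_X$ is conformally removable if and only if $H\ge2/3$;
\item[(b)] for every $p\in[1,\infty]$, $\Gamma_X$ is $W^{1,p}$-removable if and only if $H\ge p/(2p-1)$.
\end{enumerate}
\end{theorem}

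To our knowledge, the only cases known before were $H=1/2$ and those strictly above the thresholds. The critical cases do not follow from the H\"older endpoint, because $X$ is not $H$-H\"older. For the single pair $(H,p)=(1/2,\infty)$ we quote~\cite{DM}.

The next theorem describes the exceptional maps. Its regularity statement appears to be new for Brownian motion as well.

\begin{theorem}\label{thm:maps}
Let $H<2/3$ and $\beta\in(0,1)$. Almost surely the following holds. If $\beta<1-H$, some locally $\beta$-H\"older homeomorphism of $\C$ is conformal off $\Gamma_X$ and maps $\Gamma_X$ onto a set of positive area. If $\beta>1-H$, every locally $\beta$-H\"older homeomorphism of $\C$ that is conformal off $\Gamma_X$ is affine.
\end{theorem}

Non-removability comes from a deterministic criterion. We say that $f$ has a \emph{continuous local time} if there is a continuous function $\ell$ on $[0,1]\times\R$ such that, for each $I=[s,t]$, the function $\ell_I=\ell(t,\cdot)-\ell(s,\cdot)$ is the density of the image under $f$ of Lebesgue measure on $I$. We consider such functions for which, with some constant $C$,
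\begin{equation}\label{eq:hyp}
\osc_If\le C|I|^{\alpha-\varepsilon},\qquad
|\ell_I(y)-\ell_I(y')|\le C|I|^{1-\alpha-\alpha\gamma-\varepsilon}|y-y'|^\gamma
\end{equation}
for all intervals $I\subset[0,1]$ and all $y,y'\in\R$.

\begin{theorem}\label{thm:local}
Let $\alpha,\gamma\in(0,1)$ with $\alpha(1+\gamma)<1$.
\begin{enumerate}
\item[(a)] If $1\le p\le\infty$ and $\alpha<p/(2p-1)$, there is $\varepsilon>0$ such that no $f$ satisfying~\eqref{eq:hyp} has a $W^{1,p}$-removable graph.
\item[(b)] If $\alpha<2/3$ and $0<\beta<1-\alpha$, there is $\varepsilon>0$ such that, for each $f$ satisfying~\eqref{eq:hyp}, some locally $\beta$-H\"older homeomorphism of $\C$ is conformal off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area.
\end{enumerate}
\end{theorem}

The method also shows that non-removability is typical below the exponent $2/3$, and it applies to classical examples.

\begin{corollary}\label{cor}
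Let $0<\alpha<2/3$.
\begin{enumerate}
\item[(a)] There is $H\in(\alpha,1)$ such that, for every $\alpha$-H\"older function $g$, the graph of $g+X$ is almost surely not conformally removable.
\item[(b)] For all sufficiently large integers $b$, the graph of the Weierstrass function $W(x)=\sum_{k\ge0}b^{-k\alpha}\cos(2\pi b^kx)$ is not conformally removable.
\end{enumerate}
\end{corollary}

Finally we look inside the critical exponent. A \emph{modulus} is a concave increasing homeomorphism $\omega$ of $[0,\infty)$. An \emph{$\omega$-graph} is the graph of a function with $|f(x)-f(x')|\le\omega(|x-x'|)$.

\begin{theorem}\label{thm:modulus}
Let $1<p<\infty$ and let $\omega$ be a modulus.
\begin{enumerate}
\item[(a)] If $\int_0^1t^{p-1}\omega(t)^{1-2p}\,dt=\infty$, every $\omega$-graph is $W^{1,p}$-removable.
\item[(b)] If $\int_0^{1/2}t^{p-1}\omega(t)^{1-2p}\log^\varepsilon(1/t)\,dt<\infty$ for some $\varepsilon>0$, some $\omega$-graph is not $W^{1,p}$-removable.
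\end{enumerate}
In particular, if $\omega(t)=t^{p/(2p-1)}\log^\eta(1/t)$ near $0$, then all $\omega$-graphs are $W^{1,p}$-removable if and only if $\eta\le1/(2p-1)$.
\end{theorem}

For $p=2$, part (a) gives conformal removability for the modulus $t^{2/3}\log^\eta(1/t)$ whenever $\eta\le1/3$. The integral condition of~\cite[Theorem 1]{Tecu} covers $\eta<-1/3$, and the endpoint reported in~\cite{Liu} is $\eta=0$. Granting the equivalence of~\cite{Nta,OAI}, part (b) shows that $1/3$ is also the sharp value for conformal removability. We do not determine the exact condition on a general modulus, since (a) and (b) differ by the factor $\log^\varepsilon(1/t)$.

We now outline the proofs. For removability, we test the singular part of the horizontal derivative against the vertical derivative of a function concentrated near the graph. The resulting bound involves only an average of the oscillations of $f$, and this is what handles the critical Hurst index.

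For non-removability, we redistribute mass along a tree of boxes using vertical partitions of unity. This scheme comes from~\cite{K84,Tecu}, and its Brownian version from~\cite{DM}. From Liu~\cite{Liu}, who builds on~\cite{K86}, we take two further ideas: injectivity can be obtained from monotonicity, and the redistribution should preserve barycenters in each row. The Brownian trees of~\cite{DM,Liu} rely on the strong Markov property, which fails for $H\ne1/2$. We instead extract a tree from~\eqref{eq:hyp} by a pathwise counting argument along scales $L_{n+1}\approx L_n^{1+\kappa}$. We also replace the singular integrals of~\cite{Liu} by an explicit map built from a potential that is convex in $x$ and has a bounded second derivative in $y$.

Theorem~\ref{thm:modulus}(b) needs a different construction, because it cannot afford to lose a constant factor in each generation. There we let the number and the durations of the boxes depend on their masses, and we use a partition of unity that vanishes as slowly as the Sobolev exponent permits.

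\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:analytic} contains the analytic criteria and the proof of Theorem~\ref{thm:modulus}(a). Section~\ref{sec:structure} obtains a branching system of boxes from the local time. Section~\ref{sec:tree} turns it into exceptional maps and proves Theorems~\ref{thm:main}--\ref{thm:local} and Corollary~\ref{cor}. Section~\ref{sec:modulus} proves Theorem~\ref{thm:modulus}(b).

\medskip\noindent\textbf{Basic notation.}
We write $z=x+iy$, use $|\cdot|$ for length and area, and denote distributional derivatives by $D_x,D_y$. The relation $A\lesssim B$ means $A\le CB$ with $C$ independent of the scale and the location. For a modulus $\omega$ we put $\Phi=\omega^{-1}$. We fix $\phi\in C_c^\infty((-1,1))$ with $0\le\phi\le1$ and $\sum_{j\in\Z}\phi(\cdot-j)=1$.

\section{Analytic preliminaries}\label{sec:analytic}

This section gives one criterion for Sobolev removability and one for conformal non-removability. We use throughout that graphs have zero area.

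\subsection{Criteria for removability}

Extend $f$ to $\R$ by making it constant on each side of $[0,1]$. For $0<L<1$ and $0\le i\le\lceil1/L\rceil$, put
\[
I_i=[(i-1)L,(i+1)L],\qquad o_i=L+\osc_{I_i}f,\qquad
S_i=I_i\times[f(iL)-2o_i,f(iL)+2o_i].
\]

\begin{lemma}\label{lem:test}
Let $u\in W^{1,p}(\C\setminus\Gamma_f)$ be continuous on $\C$, with gradient $\nabla u=(u_x,u_y)$ off $\Gamma_f$. Then $D_yu=u_y$ on $\C$. Moreover, for each $\zeta\in C_c^\infty(\C)$, the distribution $T=D_xu-u_x$ satisfies
\begin{equation}\label{eq:test}
|T(\zeta)|\le C_\zeta\sum_i\frac{o_i}{L}\int_{S_i}|\nabla u|\qquad(0<L<1).
\end{equation}
\end{lemma}

\begin{proof}
A vertical line meets $\Gamma_f$ at most once and $u$ is continuous. Hence $u$ is locally absolutely continuous on almost every vertical line, and $D_yu=u_y$. For every test function $\psi$ it follows that
\[
T(\psi_y)=-\int(u\psi_{xy}+u_x\psi_y)=\int(u_y\psi_x-u_x\psi_y).
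\]
Take $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
\[
\psi(x,y)=\sum_i\phi\Big(\frac xL-i\Big)\chi\Big(\frac{y-f(iL)}{o_i}\Big)\int_{f(iL)}^y\zeta(x,t)\,dt.
\]
Since $\osc_{I_i}f<o_i$, we have $\psi_y=\zeta$ near $\Gamma_f$. As $T$ is supported on $\Gamma_f$, this gives $T(\zeta)=T(\psi_y)$. The $i$-th term of $\psi$ is supported in $S_i$ and its gradient is at most $C_\zeta o_i/L$, which proves~\eqref{eq:test}.
\end{proof}

\begin{proposition}\label{prop:rem}
Let $1<p<\infty$ and $q=(2p-1)/(p-1)$. If $\liminf_{L\to0}L^{2-q}\sum_io_i^q<\infty$, then $\Gamma_f$ is $W^{1,p}$-removable.
\end{proposition}

\begin{proof}
We must show that $T=0$ in Lemma~\ref{lem:test}. The rectangles $S_i$ have bounded overlap and area $8Lo_i$, and $q=p'+1$ for the conjugate exponent $p'$. By H\"older's inequality,
\[
|T(\zeta)|\lesssim\Big(L^{2-q}\sum_io_i^q\Big)^{1/p'}\|\nabla u\|_{L^p(\bigcup_iS_i)}.
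\]
The last factor tends to zero with $L$, because $|\bigcup_iS_i|\to0$.
\end{proof}

Using~\eqref{eq:test} at all scales together gains a logarithm.

\begin{proof}[Proof of Theorem~\ref{thm:modulus}(a)]
The function $G(r)=\int_{-1}^3|\nabla u|(x,f(x)+r)\,dx$ belongs to $L^p(\R)$. Let $0<h<\omega(1)$ and $L=\Phi(h)$. By concavity, $o_i\lesssim h$, so~\eqref{eq:test} yields
\[
|T(\zeta)|\,\frac{\Phi(h)}{h^2}\lesssim\frac1h\int_{-Ch}^{Ch}G(r)\,dr.
\]
By Hardy's inequality, the right side is in $L^p(dh)$. On the other hand, Fubini's theorem and the hypothesis give
\[
\int_0^{\omega(1)}\frac{\Phi(h)^p}{h^{2p}}\,dh
=\frac p{2p-1}\int_0^1t^{p-1}\big(\omega(t)^{1-2p}-\omega(1)^{1-2p}\big)\,dt=\infty.
\]
Hence $T(\zeta)=0$.
\end{proof}

\subsection{A criterion for conformal non-removability}

The next result is a variant of~\cite[Proposition 2.1]{Liu}. It uses the classical fact that $(V_x,-V_y)$ is monotone when $V$ is convex in $x$ and concave in $y$~\cite{Roc}. The facts about quasiconformal maps that we need are in~\cite{AIM}.

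\begin{proposition}\label{prop:conf}
Let $E$ be compact with zero area, and let $V\in C_c^1(\C)$ be real-valued and smooth off $E$. Suppose that $V_x\notin W^{1,1}_{\rm loc}(\C)$ and that, for some $M>0$,
\[
D_x^2V\ge-M\ \text{ and }\ |D_y^2V|\le M\ \text{ on }\C,\qquad |V_{xx}|\le M\ \text{ off }E.
\]
Then some homeomorphism of $\C$ is conformal off $E$ and maps $E$ onto a set of positive area. If $\nabla V$ is $\beta$-H\"older and $\beta'<\beta$, it can be chosen locally $\beta'$-H\"older.
\end{proposition}

\begin{proof}
Let $0<\delta<1/4$ and $t=\delta/M$, and define $F=(x+tV_x,\;y-tV_y)$. If $V$ is replaced by a mollification, the symmetric part of $DF$ is $\operatorname{diag}(1+tV_{xx},1-tV_{yy})\ge(1-\delta)\operatorname{Id}$. Integrating along segments and passing to the limit, we get
\[
(F(z)-F(w))\cdot(z-w)\ge(1-\delta)|z-w|^2.
\]
Thus $F$ is injective and proper. By invariance of domain it is a homeomorphism of $\C$, and its inverse is Lipschitz. Off $E$ we have
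\[
F_{\bar z}=\tfrac t2(V_{xx}+V_{yy}),\qquad F_z=1+\tfrac t2(V_{xx}-V_{yy})-itV_{xy},
\]
so $|F_{\bar z}|\le2\delta|F_z|$ there, however large $V_{xy}$ may be.

If $F(E)$ had zero area, the Lipschitz homeomorphism $F^{-1}$ would be quasiconformal. Then $F$ would be quasiconformal too, contradicting $V_x\notin W^{1,1}_{\rm loc}$. So $|F(E)|>0$.

Let $\Psi$ be a quasiconformal homeomorphism of $\C$ whose Beltrami coefficient equals that of $F^{-1}$ off $F(E)$ and vanishes on $F(E)$. Then $\Psi\circ F$ is conformal off $E$, and $|\Psi(F(E))|>0$. Finally, $\Psi$ is locally H\"older with exponent $(1-2\delta)/(1+2\delta)$, and $\delta$ may be taken arbitrarily small.
\end{proof}

\section{Multi-scale structure of fractional Brownian graphs}\label{sec:structure}

We first define the combinatorial structure needed in Section~\ref{sec:tree} and derive it from~\eqref{eq:hyp}. We then verify~\eqref{eq:hyp} for fractional Brownian motion.

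\subsection{Branching systems}

Let $L_n,h_n,R_n$ be positive numbers and $m_n$ positive integers. Assume that $1/L_0$ and $L_n/L_{n+1}\ge2$ are integers, that $h_{n+1}\le h_n/2$, and that $h_n\le R_n\to0$. A \emph{box of level $n$} is a pair $(I,y)$ with $I=[kL_n,(k+1)L_n]\subset[0,1]$, $k\in\Z$, and $y\in h_n\Z$.

\begin{definition}\label{def:system}
A \emph{branching system} for $f$ consists of sets $\mathcal N_n$ of boxes of level $n$, with $\mathcal N_0\ne\emptyset$, and a \emph{marked point} $c\in\operatorname{int}I$ for each $(I,y)\in\mathcal N_n$, such that:
\begin{enumerate}
\item[(i)] $|f-y|\le R_n$ on $I$;
\item[(ii)] for every $y'\in h_{n+1}\Z$ with $|y'-y|\le2h_n$, each of the two closed intervals into which $c$ divides $I$ contains at least $m_n$ intervals $I'$ with $(I',y')\in\mathcal N_{n+1}$.
\end{enumerate}
We write $\Theta_n=\prod_{k<n}(2/m_k)$.
\end{definition}

\begin{proposition}\label{prop:system}
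Let $\alpha,\gamma$ be as in Theorem~\ref{thm:local}, and let $\kappa>0$ be small enough in terms of $\alpha$ and $\gamma$. If $f$ satisfies~\eqref{eq:hyp} with $\varepsilon=\kappa^4$, it has a branching system with
\[
\tfrac12L_n^{1+\kappa}\le L_{n+1}\le L_n^{1+\kappa},\qquad h_n=L_n^{\alpha+2\kappa^2/\gamma},\qquad R_n=CL_n^{\alpha-\varepsilon},\qquad\Theta_n\lesssim L_n^{1-\alpha-2\kappa}.
\]
Here $L_0$ may be taken arbitrarily small.
\end{proposition}

\begin{proof}
Choose the $L_n$ to be powers of $2$ satisfying the first pair of inequalities. Below, $o(1)$ denotes a quantity that tends to zero with $L_0$, uniformly in $n$. Since $\ell_I$ is continuous and vanishes off $f(I)$, the two bounds in~\eqref{eq:hyp} give
\begin{equation}\label{eq:sup}
\|\ell_I\|_\infty\lesssim|I|^{1-\alpha-2\varepsilon}.
\end{equation}
Put $\lambda_n=L_n^{1-\alpha+\kappa^2}$. For every interval $J$ with $|J|\le L_n$, we also have
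\begin{equation}\label{eq:stable}
|\ell_J(y)-\ell_J(y')|\lesssim L_n^{1-\alpha+2\kappa^2-\varepsilon}=o(1)\lambda_n
\qquad\text{if }|y-y'|\le2h_n.
\end{equation}

Let $\mathcal N_n$ consist of the boxes $(I,y)$ of level $n$ with $\ell_I(y)\ge\lambda_n$. Mark a point $c$ that divides $I$ into intervals $I^-,I^+$ with $\ell_{I^-}(y)=\ell_{I^+}(y)$. Condition (i) holds because $y\in f(I)$.

If $|I|=L_0$, then $\ell_I$ has integral $L_0$ and its support has length at most $R_0$. Thus $\max\ell_I\gtrsim L_0^{1-\alpha+\varepsilon}$, which is much larger than $\lambda_0$. By~\eqref{eq:stable}, $\mathcal N_0\neq\emptyset$.

To check (ii), fix $(I,y)\in\mathcal N_n$ and an admissible $y'$. By~\eqref{eq:stable}, $\ell_{I^\pm}(y')\ge\lambda_n/3$. Each interval $I'\subset I$ of level $n+1$ with $\ell_{I'}(y')>0$ lies in
\[
\{x\in I:|f(x)-y'|\le R_{n+1}\},
\]
a set of measure at most $2R_{n+1}\|\ell_I\|_\infty$. Hence the intervals $I'$ with $\ell_{I'}(y')<\lambda_{n+1}$ contribute to $\ell_I(y')$ at most
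\[
\frac{2R_{n+1}\|\ell_I\|_\infty}{L_{n+1}}\,\lambda_{n+1}
\lesssim L_n^{1-\alpha-2\varepsilon}L_{n+1}^{\kappa^2-\varepsilon}
\le\lambda_nL_n^{\kappa^3-(3+\kappa)\varepsilon}=o(1)\lambda_n.
\]
So the intervals with $(I',y')\in\mathcal N_{n+1}$ carry at least $\lambda_n/4$ of each of $\ell_{I^\pm}(y')$.

Write $\Lambda_n=L_n/L_{n+1}$, so that $L_n\ge\Lambda_n^{-1/\kappa}$. By~\eqref{eq:sup}, the number of these intervals that overlap a given side is at least a constant times
\[
\lambda_nL_{n+1}^{-(1-\alpha-2\varepsilon)}
=\Lambda_n^{1-\alpha-2\varepsilon}L_n^{\kappa^2+2\varepsilon}
\ge\Lambda_n^{1-\alpha-3\kappa/2}.
\]
At most one of them has $c$ in its interior. For small $L_0$, (ii) therefore holds with $m_n=\lceil2\Lambda_n^{1-\alpha-2\kappa}\rceil$. This gives $\Theta_n\le(L_n/L_0)^{1-\alpha-2\kappa}$.
\end{proof}

\subsection{The local time estimate}

The following lemma is a standard consequence of Berman's method~\cite{Ber}; see also~\cite{GH}. We recall the argument to record the exponents and to allow a drift.

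\begin{lemma}\label{lem:loctime}
Let $g$ be a continuous deterministic function, and let $\gamma\in(0,1)$ satisfy $H(1+2\gamma)<1$. Almost surely, $g+X$ has a continuous local time that satisfies the second bound in~\eqref{eq:hyp} with $\alpha=H$, for every $\varepsilon>0$ and some $C=C(\varepsilon)$.
\end{lemma}

\begin{proof}
The moving average representation~\cite{MVN} gives $\Var(X_t\mid X_r,\,r\le s)\ge c(t-s)^{2H}$ for $s<t$. For $0=t_0<\dots<t_k$, the correlation matrix of the $k$ increments therefore has determinant at least $c^k$. Its eigenvalues are at most $k$, so they are also bounded below. Thus, with $v_j=\xi_j+\dots+\xi_k$,
\begin{equation}\label{eq:lnd}
\Var\Big(\sum_j\xi_jX_{t_j}\Big)\ge c_k\sum_jv_j^2(t_j-t_{j-1})^{2H}.
\end{equation}
Fix $\gamma_1\in(\gamma,1)$ with $H(1+2\gamma_1)<1$. In the Fourier formula for moments of local time, $g$ contributes only a factor of modulus one. So for even $k$,
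\[
\E|\ell_I(y)-\ell_I(y')|^k\le C_k|y-y'|^{k\gamma_1}\int_{I^k}\int_{\R^k}\prod_j|\xi_j|^{\gamma_1}\,e^{-\frac12\Var(\sum_j\xi_jX_{t_j})}\,d\xi\,dt.
\]
Order the $t_j$, and use~\eqref{eq:lnd} with $t_0$ increased to the left endpoint of $I$. Since $\xi_j=v_j-v_{j+1}$, where $v_{k+1}=0$, the product is bounded by a sum of monomials $\prod_j|v_j|^{d_j}$ with $0\le d_j\le2\gamma_1$ and $\sum_jd_j=k\gamma_1$. Integration in $v$ produces the integrable function $\prod_j(t_j-t_{j-1})^{-H(1+d_j)}$. Hence
\[
\E|\ell_I(y)-\ell_I(y')|^k\le C_k|I|^{k(1-H-H\gamma_1)}|y-y'|^{k\gamma_1}.
\]
The same computation gives $\E\,\ell_I(y)^k\le C_k|I|^{k(1-H)}$.

Kolmogorov's theorem now provides a continuous local time. For large $k$ it also gives $\E[\ell_I]_\gamma^k\le C_{k,N}|I|^{k(1-H-H\gamma_1)}$, where $[\,\cdot\,]_\gamma$ is the H\"older seminorm on $[-N,N]$.

We may assume $\varepsilon<1-H-H\gamma$. Choose $H(\gamma_1-\gamma)<\varepsilon/2$ and $k>2/\varepsilon$. Then
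\[
\E\sum_{I\text{ dyadic}}|I|^{-k(1-H-H\gamma-\varepsilon)}[\ell_I]_\gamma^k\lesssim\sum_{I\text{ dyadic}}|I|^{k\varepsilon/2}<\infty.
\]
Taking an integer $N>\sup|g+X|$ proves the bound for dyadic intervals. Up to endpoints, a general interval is a union of dyadic ones with at most two of each length, and the bound follows by summation.
\end{proof}

\section{From the tree to non-removability}\label{sec:tree}

We now unfold a branching system into a tree and build the potential required by Proposition~\ref{prop:conf}. Its horizontal derivative is the exceptional Sobolev function.

\subsection{The potential}

\begin{proposition}\label{prop:tree}
Suppose that $f$ has a branching system with $\sum_n\Theta_n<\infty$.
\begin{enumerate}
\item[(a)] If $\sum_n\Theta_nh_{n+1}^{-1}R_n^{1/p}<\infty$, then $\Gamma_f$ is not $W^{1,p}$-removable.
\item[(b)] If $\sum_n\Theta_nL_nh_{n+1}^{-2}<\infty$, some homeomorphism of $\C$ is conformal off $\Gamma_f$ and maps $\Gamma_f$ onto a set of positive area.
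\item[(c)] In (b), suppose also that $L_n\le h_{n+1}$ and $\Theta_n\lesssim L_{n+1}^\beta$ for some $\beta\in(0,1)$. Then, for any $\beta'<\beta$, the homeomorphism can be chosen locally $\beta'$-H\"older.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The tree.} Each vertex $P$ of level $n$ carries a box $(I_P,y_P)\in\mathcal N_n$ and its marked point $c_P$. The root $O$ carries any box of $\mathcal N_0$. For each \emph{row} $y'$ as in Definition~\ref{def:system}(ii), give $P$ exactly $m_n$ children on each side of $c_P$, with distinct intervals. Different vertices are allowed to carry the same box.

In a given row, the average of the marked points of the left children is less than $c_P$, and that of the right children is greater. We can therefore choose weights $0\le w_Q\le1/m_n$ such that, in each row,
\begin{equation}\label{eq:bary}
\sum_Qw_Q=1,\qquad\sum_Qw_Qc_Q=c_P.
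\end{equation}
Put $\phi_P(y)=\phi((y-y_P)/h_n)$ for $P$ of level $n$. Set $\theta_O=\phi_O$, and $\theta_Q=w_Q\theta_P\phi_Q$ for each child $Q$ of $P$. The functions $\phi_Q$ of the different rows sum to $1$ on $\supp\theta_P$. Since $\sum_{k\le n}h_k^{-1}\le2h_n^{-1}$, the Leibniz rule gives
\begin{equation}\label{eq:theta}
\|(\theta_P\phi_Q)^{(i)}\|_\infty\lesssim2^{-n}\Theta_nh_{n+1}^{-i}\quad(i=0,1,2),\qquad\|\theta_P\|_\infty\le2^{-n}\Theta_n.
\end{equation}
A given $y$ lies in $\supp\phi_Q$ for at most two rows. By induction, for each $(x,y)$, at most $2^n$ vertices of level $n$ satisfy $x\in\operatorname{int}I_P$ and $y\in\supp\theta_P$.

\emph{Step 2. The increments.} Define
\[
V_n(x,y)=\sum_{P\text{ of level }n}\theta_P(y)\,(x-c_P)_+,\qquad\Delta_n=V_{n+1}-V_n.
\]
Then
\[
\Delta_n=\sum_P\sum_{y'}\theta_P(y)\,\phi\Big(\frac{y-y'}{h_{n+1}}\Big)\,g_{P,y'}(x),
\qquad g_{P,y'}(x)=\sum_{Q\text{ in row }y'}w_Q(x-c_Q)_+-(x-c_P)_+.
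\]
By~\eqref{eq:bary}, $g_{P,y'}$ has compact support in $\operatorname{int}I_P$. Also $|g_{P,y'}'|\le1$, so $|g_{P,y'}|\le L_n$. With $\partial_x$ denoting the right derivative, Step 1 gives
\begin{equation}\label{eq:incr}
|\partial_y^i\Delta_n|\lesssim\Theta_nL_nh_{n+1}^{-i},\qquad
|\partial_y^i\partial_x\Delta_n|\lesssim\Theta_nh_{n+1}^{-i}\qquad(i=0,1,2).
\end{equation}
Both $\Delta_n$ and $D_x^2V_n$ are supported in the set
\[
N_n=\{(x,y):0\le x\le1,\ |y-f(x)|\le2R_n\},
\]
which has area $4R_n$.

Thus $V_n$ converges uniformly to a function $V$ that is convex in $x$, and $\partial_xV_n$ converges uniformly to $u=\partial_xV$. The only discontinuities of $\partial_xV_n$ are jumps of size at most $\Theta_n$ across the lines $x=c_P$. Hence $u$ is continuous.

Every point off $\Gamma_f$ has a neighborhood that misses $N_n$ for all large $n$. So $V$ is smooth off $\Gamma_f$, and $u_x=0$ there. But $u(0,y)=0$ and $u(1,y)=\theta_O(y)$, so $u\notin W^{1,1}_{\rm loc}(\C)$.

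\emph{Step 3. Proof of (a).} By~\eqref{eq:incr}, $\|\partial_y\partial_x\Delta_n\|_{L^p}\lesssim\Theta_nh_{n+1}^{-1}R_n^{1/p}$. Hence the gradient of $u$ off $\Gamma_f$ is in $L^p$ on bounded sets. Multiplying $u$ by a cutoff equal to $1$ near $\Gamma_f$ gives a continuous function in $W^{1,p}(\C\setminus\Gamma_f)$ that is not in $W^{1,p}(\C)$.

\emph{Step 4. Proof of (b).} The series $\sum_n\partial_y\Delta_n$ and $\sum_n\partial_y^2\Delta_n$ now converge uniformly, so $V\in C^1$. Choose a smooth function $\chi$ equal to $(x-c_O)_+$ outside $[0,1]$. Then $V-\theta_O(y)\chi(x)$ has compact support and satisfies the hypotheses of Proposition~\ref{prop:conf}.

\emph{Step 5. Proof of (c).} It suffices to show that $\nabla V$ is locally $\beta$-H\"older. Let $z,z'$ lie in a fixed bounded set, with $L_{n+1}<|z-z'|\le L_n$. By~\eqref{eq:incr},
\[
|\nabla(V-V_n)|\lesssim\sum_{k\ge n}\Theta_k\lesssim L_{n+1}^\beta.
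\]
Changing $x$ by at most $L_n$ changes $\partial_xV_n$ by $O(\Theta_n)=O(L_{n+1}^\beta)$. The derivative $\partial_y^2V_n$ is bounded uniformly in $n$, and
\[
|\partial_y\partial_xV_n|\lesssim1+\sum_{k<n}\Theta_kh_{k+1}^{-1}\lesssim1+\sum_{k<n}L_k^{\beta-1}\lesssim L_n^{\beta-1}.
\]
Together these bounds give $|\nabla V(z)-\nabla V(z')|\lesssim|z-z'|^\beta$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main}--\ref{thm:local} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For the system of Proposition~\ref{prop:system}, we have $\sum_n\Theta_n<\infty$ and
\[
\Theta_nh_{n+1}^{-1}R_n^{1/p}\lesssim L_n^{1-2\alpha+\alpha/p-O(\kappa)},\qquad
\Theta_nL_nh_{n+1}^{-2}\lesssim L_n^{2-3\alpha-O(\kappa)}.
\]
For small $\kappa$, the first exponent is positive if $\alpha<p/(2p-1)$, and the second is positive if $\alpha<2/3$. Given $\beta<\beta_1<1-\alpha$, small $\kappa$ and $L_0$ also ensure that $L_n\le h_{n+1}$ and $\Theta_n\lesssim L_{n+1}^{\beta_1}$. Now apply Proposition~\ref{prop:tree}.
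\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:maps}]
Almost surely, $X$ is H\"older of every order less than $H$. By Lemma~\ref{lem:loctime}, it satisfies~\eqref{eq:hyp} with $\alpha=H$, a fixed $\gamma$, and every $\varepsilon>0$. Theorem~\ref{thm:local} then gives all the non-removability assertions and the first half of Theorem~\ref{thm:maps}.

Let $H>1/2$ and $p=H/(2H-1)$, so that $q=1/(1-H)$ in Proposition~\ref{prop:rem}. Self-similarity, stationarity of increments, and the finiteness of the moments of $\sup_{[0,1]}|X|$ give $\E\,o_i^q\lesssim L^{Hq}$. Therefore
\[
\E\Big[L^{2-q}\sum_io_i^q\Big]\lesssim L^{1-q(1-H)}=1.
\]
Apply Fatou's lemma along $L=2^{-n}$. By Proposition~\ref{prop:rem}, $\Gamma_X$ is almost surely removable for this $p$, and hence for all larger exponents. These include $p=2$ when $H\ge2/3$, which gives conformal removability. The remaining case is the almost sure $W^{1,\infty}$-removability of the Brownian graph, proved in~\cite{DM}.

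Finally, $\Gamma_X$ has Hausdorff dimension at most $2-H$, so $\mathcal H^{1+\beta}(\Gamma_X)=0$ for $\beta>1-H$. By Dolzhenko's theorem~\cite{Dol}, a locally $\beta$-H\"older function that is holomorphic off a compact set of zero $\mathcal H^{1+\beta}$-measure is entire. An injective entire function is affine.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) Fix $\gamma\in(0,1)$ with $\alpha(1+2\gamma)<1$, and take $\varepsilon$ from Theorem~\ref{thm:local}(b). Choose $H\in(\alpha,\alpha+\varepsilon/4)$ with $H(1+2\gamma)<1$. Then $g+X$ is $\alpha$-H\"older, and Lemma~\ref{lem:loctime}, applied with $\varepsilon/2$, shows that it satisfies~\eqref{eq:hyp}.

(b) Let $W_n$ be the sum of the terms with $k<n$. For large $b$, it is Lipschitz with constant $4\pi b^{(n-1)(1-\alpha)}$. Put $L_n=b^{-n}$ and $h_n=b^{-n\alpha}/8$. Let $\mathcal N_n$ consist of the boxes $([a,a+L_n],y)$ with $|y-W_n(a)|\le2h_n$, marked at their midpoints. Condition (i) holds with $R_n=Ch_n$. On such an interval, for large $b$,
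\[
|W_{n+1}(x)-W_n(a)-8h_n\cos(2\pi b^nx)|\le h_n.
\]
If $|y'-y|\le2h_n$, then $W_{n+1}$ takes the value $y'$ in each half of the interval, at a point $x_0$ where the cosine has modulus at most $5/8$. This point is at distance at least $L_n/10$ from the ends of that half.

Every interval of level $n+1$ whose left endpoint is within $L_nb^{-\alpha}/(16\pi)$ of $x_0$ forms a box of $\mathcal N_{n+1}$ with $y'$. So (ii) holds with $m_n=\lfloor b^{1-\alpha}/(8\pi)\rfloor$. Then $\Theta_n\le(Cb^{\alpha-1})^n$ and $\Theta_nL_nh_{n+1}^{-2}\lesssim(Cb^{3\alpha-2})^n$, with $C$ absolute. For large $b$, Proposition~\ref{prop:tree}(b) applies.
\end{proof}

\section{Non-removable graphs at the critical exponent}\label{sec:modulus}

This section proves Theorem~\ref{thm:modulus}(b). We construct the vertical profiles first and assign time intervals to them afterwards. A vertex normally receives a duration comparable to its mass. Vertices of very small mass need extra time to respect the modulus, and the main estimate shows that the total extra time is finite. The notation is independent of Sections~\ref{sec:structure} and~\ref{sec:tree}.

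\subsection{Construction of the profiles}

Put $a=1-1/p$. Choose successively
\[
A>p/\varepsilon,\qquad\sigma\in(a,1)\ \text{ with }\ A(\sigma-a)<a,\qquad r>p\ \text{ with }\ r(1-\sigma)<1.
\]
Let $K\ge2$ be an integer, to be fixed in Lemma~\ref{lem:light}. Put $h_n=K^{-n}$ and $\lambda_n=(n+1)^{-\varepsilon/p}$.

Since $\omega(t)\gtrsim t$ on $[0,1]$, the hypothesis and Fubini's theorem give
\[
\int_0^{1/2}\Phi(h)^ph^{-2p}\log^\varepsilon(1/h)\,dh<\infty.
\]
As $\Phi$ is increasing, the sequence $d_n=\Phi(h_n)/(\lambda_nh_n^{1+a})$ is in $\ell^p$. So is $e_n=\sup_k2^{-|n-k|}d_k$. The numbers $M_n=e_nh_n^{1+a}$ satisfy
\begin{equation}\label{eq:M}
\Phi(h_n)\le\lambda_nM_n,\qquad\tfrac12K^{1+a}\le M_n/M_{n+1}\le2K^{1+a}.
\end{equation}

Define $s$ on $[0,1]$ by $s(t)=2^{\sigma-1}t^\sigma$ for $t\le1/2$ and $s(1-t)=1-s(t)$. Let $\psi(t)=s(1-|t|)$ for $|t|\le1$, and $\psi=0$ elsewhere. The integer translates of $\psi$ sum to $1$, and $\psi'\in L^r$.

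Each vertex $P$ of level $n$ in our tree has a center $y_P\in h_n\Z$ and a \emph{profile} $\theta_P\ge0$ supported in $J_P=[y_P-h_n,y_P+h_n]$. Its \emph{mass} is $\mu_P=\int\theta_P$. We write $\psi_P(y)=\psi((y-y_P)/h_n)$. The root $O$ has center $0$ and profile $M_0\psi$.

Given $P$ and $|j|\le K-1$, let $\chi_j(y)=\psi((y-y_P)/h_{n+1}-j)$. For $j=\pm(K-1)$, modify $\chi_j$ to equal $1$ on the corresponding outermost subinterval of $J_P$ of length $h_{n+1}$. Then $\sum_j\chi_j=1$ on $J_P$. Set
\[
\mu_{P,j}=\int\theta_P\chi_j,\qquad m_{P,j}=\max\{2,\lceil\mu_{P,j}/M_{n+1}\rceil\}.
\]
In row $j$, give $P$ exactly $m_{P,j}$ children, each with center $y_P+jh_{n+1}$ and profile $\theta_P\chi_j/m_{P,j}$. The profiles of the children sum to $\theta_P$. Thus each level has total mass $M_0$, and every vertex of level $n$ has mass at most $M_n$.

\begin{lemma}\label{lem:distortion}
There are constants $c,C>0$, independent of $K$, such that for each $P$ of level $n$,
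\[
\|\theta_P\|_\infty\le C\mu_Ph_n^{-1},\qquad\|\theta_P'\|_{L^r}\le C\mu_Ph_n^{1/r-2},\qquad\mu_{P,j}\ge c\mu_PK^{-1-\sigma}.
\]
\end{lemma}

\begin{proof}
Write $\theta_P=w_P\psi_P$ on $\operatorname{int}J_P$, and put $B_P=h_n^{1-1/r}\|(\log w_P)'\|_{L^r(J_P)}$. For a child $Q$ in row $j$,
\[
w_Q=w_P\,v/m_{P,j},\qquad\text{where }v=\psi_P\chi_j/\psi_Q.
\]
We estimate $v$ in the coordinate $t=(y-y_Q)/h_{n+1}\in(-1,1)$.

Where $|j+t|\le K-1$, we have $v=\psi((j+t)/K)$. Since $|\psi'(\xi)|/\psi(\xi)\le C((1-|\xi|)^{-1}+|\xi|^{\sigma-1})$, it follows that
\[
|(\log v)'|\le C(1+|j+t|^{\sigma-1}).
\]
On the outer half of an extreme row, $v=K^{-\sigma}2^{\sigma-1}(1-|t|)^\sigma/s(1-|t|)$. This is constant for $|t|\ge1/2$, and $|(\log v)'|\le C|t|^{\sigma-1}$.

The function $v$ is continuous and positive. As $r(1-\sigma)<1$, we get $\|(\log v)'\|_{L^r(-1,1)}\le C$. Hence $B_Q\le K^{1/r-1}B_P+C$. Since $B_O=0$, the numbers $B_P$ are bounded independently of $K$.

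Consequently $w_P$ is comparable to $\mu_P/h_n$ on $J_P$, and the first two estimates follow. For the third, observe that $\chi_j\ge1/2$ and $\psi_P\ge K^{-\sigma}/2$ where $|t|\le1/2$.
\end{proof}

Call a vertex $P$ of level $n$ \emph{light} if $\mu_P<\Phi(h_n)$, and write $n(P)$ for its level.

\begin{lemma}\label{lem:light}
If $K$ is large enough, then $\sum_{P\text{ light}}\Phi(h_{n(P)})<\infty$.
\end{lemma}

\begin{proof}
Put $\rho_P=\mu_P/M_{n(P)}$ and $Z_n=M_n\sum_{n(P)=n}\rho_P^{-A}$. Consider a child $Q$ in row $j$ of a vertex $P$ of level $n$.

If $\mu_{P,j}\ge M_{n+1}$, then $\rho_Q\ge1/2$, so $M_{n+1}\rho_Q^{-A}\le2^{A+1}\mu_Q$. All such children together contribute at most $2^{A+1}M_0$ to $Z_{n+1}$.

Otherwise $m_{P,j}=2$, so $P$ has at most $4K$ children of this second kind. By Lemma~\ref{lem:distortion} and~\eqref{eq:M}, each satisfies $\rho_Q\ge(c/4)K^{a-\sigma}\rho_P$. Therefore
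\[
Z_{n+1}\le2^{A+1}M_0+8(4/c)^AK^{A(\sigma-a)-a}Z_n.
\]
Fix $K$ so that the coefficient of $Z_n$ is at most $1/2$. Then $Z=\sup_nZ_n$ is finite.

A light vertex of level $n$ has $\rho_P<\lambda_n$, so there are at most $Z\lambda_n^A/M_n$ of them. By~\eqref{eq:M}, the sum in the lemma is at most $Z\sum_n\lambda_n^{A+1}$. This is finite because $A\varepsilon/p>1$.
\end{proof}

\subsection{Construction of the graph and proof of Theorem~\ref{thm:modulus}(b)}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}(b)]
\emph{Step 1. Ordering the vertices.} We order each level so that consecutive centers at level $n$ differ by at most $h_n$. Suppose that level $n$ is ordered. Let $P'$ be the successor of $P$, with $P'=P$ if $P$ is last. Run through the rows of $P$ in unit steps as follows.
\begin{itemize}
\item If $y_{P'}=y_P+h_n$, go from $0$ down to $-(K-1)$ and then up to $K-1$.
\item If $y_{P'}=y_P-h_n$, use the reflection of this walk.
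\item If $y_{P'}=y_P$, use the first walk and then return to row $1$.
\end{itemize}
Each row is visited once or twice. Since $m_{P,j}\ge2$, we can pause in the rows so that row $j$ is visited exactly $m_{P,j}$ times. This orders the children of $P$. The first has center $y_P$, and the last has its center within $h_{n+1}$ of $y_{P'}$. Concatenating these lists orders level $n+1$ as required.

\emph{Step 2. The function $f$.} Let $\tau_P$ be $\mu_P$ plus the sum of $\Phi(h_{n(Q)})$ over the light vertices $Q$ in the subtree rooted at $P$, including $P$ itself. By Lemma~\ref{lem:light}, $\tau_P<\infty$. Moreover, $\tau_P\ge\Phi(h_{n(P)})$, and $\tau_P$ is at least the sum of $\tau_Q$ over the children $Q$ of $P$.

Set $I_O=[0,\tau_O]$. Divide each $I_P$ among the children of $P$, in order, with lengths proportional to $\tau_Q$. By induction, $|I_P|\ge\tau_P\ge\Phi(h_{n(P)})$.

Let $f_n$ be the step function equal to $y_P$ on $I_P$ for $P$ of level $n$, taken right-continuous at the division points. Since $|f_{n+1}-f_n|\le h_n$, these functions converge to a function $f$ with $|f-f_n|\le2h_n$. Two points at distance at most $\Phi(h_n)$ lie in the same interval of level $n$ or in adjacent ones. Their values under $f$ therefore differ by at most $5h_n$. It follows that
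\[
|f(x)-f(x')|\le5K\omega(|x-x'|).
\]
By concavity, rescaling the two axes turns the graph $\Gamma$ of $f$ into an $\omega$-graph over $[0,1]$. Such a rescaling preserves Sobolev removability, so it suffices to treat $\Gamma$.

\emph{Step 3. The exceptional function.} Let $F_P(x)=|I_P\cap(-\infty,x]|/|I_P|$ and
\[
u_n(x,y)=\sum_{n(P)=n}\theta_P(y)F_P(x).
\]
The difference $u_{n+1}-u_n$ vanishes for $x\notin I_O$. For $x\in I_P$, with $P$ of level $n$, it equals
\[
\sum_{Q\text{ child of }P}\theta_Q(y)\big(F_Q(x)-F_P(x)\big).
\]
So it is supported where $|y-f(x)|\le3h_n$. By Lemma~\ref{lem:distortion} and $\sum_Q\mu_Q=\mu_P\le M_n$, we have, uniformly in $x$,
\begin{equation}\label{eq:last}
|u_{n+1}-u_n|\lesssim e_nh_n^a,\qquad\|\partial_y(u_{n+1}-u_n)(x,\cdot)\|_{L^r}\lesssim e_nh_n^{1/r-1/p}.
\end{equation}
Thus $u_n$ converges uniformly to a continuous function $u$. Near any point off $\Gamma$, the function $u$ agrees with $u_n$ for all large $n$ and does not depend on $x$. Since $u(0,y)=0$ and $u(\tau_O,y)=\theta_O(y)$, we conclude that $u\notin W^{1,1}_{\rm loc}(\C)$.

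It remains to bound $u_y$. Fix $x\in I_O$, and let $Y_k=\{y:3h_{k+1}<|y-f(x)|\le3h_k\}$. Only the increments with $n\le k$ are nonzero on $Y_k$. By~\eqref{eq:last} and H\"older's inequality,
\[
\|\partial_y(u-u_0)(x,\cdot)\|_{L^p(Y_k)}\lesssim\sum_{n\le k}e_nK^{-(k-n)(1/p-1/r)}.
\]
Since $r>p$, Young's inequality for sequences gives $\|\partial_y(u-u_0)(x,\cdot)\|_{L^p(\R)}\lesssim\|e\|_{\ell^p}$, uniformly in $x$. Hence the gradient of $u$ off $\Gamma$ is in $L^p$ on bounded sets. Multiplying $u$ by a cutoff equal to $1$ near $\Gamma$ shows that $\Gamma$ is not $W^{1,p}$-removable.
\end{proof}

\end{document}
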